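# Realizing Passive Markovian Models by Networks of Polynomial Size

Claude

*Autonomous unpublished manuscript*

**Abstract:** A passive linear law with finitely many internal variables is described by a rational positive-real function. Bott and Duffin proved in 1949 that every such function is the impedance of a network of resistors, inductors and capacitors, with no transformers. In mechanical terms, the law is reproduced by dashpots, springs and inerters, with no levers. Their network and its later refinements have a number of elements exponential in the degree $n$ of the function.

We prove that $O(n^9)$ elements always suffice. The realization is exact, and the bound is independent of the positions of the poles and zeros. The proof splits the function into pieces whose reciprocals consist of a large instantaneous part and a memory. Each memory is written in terms of internal variables, and each internal variable is realized with a bounded number of elements.

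## 1 Introduction

A linear system with memory can be described by differential equations for internal variables, or by an assembly of elementary components. Passing from the assembly to the equations is routine. The opposite passage is the problem of network synthesis. It is always possible for a passive system, but the known general constructions double the network each time the degree is lowered by two. This paper shows that the resulting exponential growth is unnecessary.

Our language of memory and internal variables follows the treatment of one-dimensional viscoelasticity by Bhattacharya, Liu, Stuart and Trautner [1]. There the homogenized law is, in the Laplace domain, a harmonic mean of elementary laws. Expansion at infinity separates it into an instantaneous part and a memory. For a medium with finitely many pieces, a sign argument confines the poles of the memory to a line, and every pole becomes one internal variable. Analogous steps appear here in the direction of synthesis, with pieces chosen in frequency instead of in space. The additional observation is that an instantaneous part can be spent to do the work of transformers.

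Subsection 1.1 formulates the problem and Subsection 1.2 discusses earlier work. Subsection 1.3 lists the results, and Subsection 1.4 fixes notation.

### 1.1 Set-up

#### 1.1.1 Passive Markovian Models

Let a velocity $v$ and a force $f$ be related through internal variables $\xi\in\mathbb R^r$ by
$$\dot\xi=\mathsf A\xi+\mathsf b v,\qquad f=\mathsf c\cdot\xi+\mathsf d v+\mathsf e\dot v,\qquad \xi(0)=0 .$$
In the Laplace domain $\hat f=Y(s)\hat v$, where the *admittance* $Y$ is a real rational function. Its reciprocal $Z$ is the *impedance*. The *degree* of a rational function is the larger of the degrees of its numerator and denominator in lowest terms. Here it is at most $r+1$.

The model is passive when $Y$ is *positive-real*, that is, analytic with $\operatorname{Re}Y\ge0$ in $\operatorname{Re}s>0$. All positive-real functions in this paper are real and rational.

#### 1.1.2 Networks

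A *network* is a finite graph with two terminals in which every edge $e$ carries an admittance $y_e(s)$ of the form $c$, $c/s$ or $cs$, with $c>0$. These *elements* are resistors, inductors and capacitors, or equivalently dashpots, springs and inerters [2]. For $s>0$ the admittance of the network is
$$Y(s)=\min\sum_{e=\{i,j\}}y_e(s)(v_i-v_j)^2, \tag{1.1}$$
where the minimum is over real potentials that differ by $1$ at the terminals. The values for $s>0$ determine the rational function $Y$.

#### 1.1.3 The Size Problem

Let $\ell(Z)$ be the least number of elements in a network with impedance $Z$. The problem is to determine how fast $\ell(Z)$ can grow with the degree of $Z$, and in particular whether exponential growth is unavoidable.

### 1.2 Literature Review

Foster [3] realized lossless functions with as many elements as the degree. Brune [4] realized every positive-real function with a linear number of elements, and Darlington [5] did so with a single resistor. Both of these constructions use transformers.

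Bott and Duffin [6] removed the transformers. One cycle of their procedure uses six reactive elements and leaves two functions of degree at most $n-2$, so the size of the network is of order $2^{n/2}$. Reza [7], Pantell [8], and Fialkow and Gerst [9] lowered six to five, which leaves the growth rate unchanged.

Miyata [10] split the real part of $Z$ into nonnegative summands that are realized separately. His method needs the numerator of the real part to have nonnegative coefficients in $\omega^2$, possibly after multiplication by a surplus factor. The degree of that factor is not bounded in terms of $n$, and no factor works if the real part vanishes at a positive frequency.

Interest in the size of realizations was renewed by the inerter [2] and by Kalman [11]. Hughes and Smith [12] showed that six reactive elements are needed by series-parallel networks for certain functions of degree two. Hughes [13] showed that five are needed by general networks for certain such functions, and noted that the general procedures had not improved since the 1950s. As far as we know, no subexponential bound valid for all positive-real functions has been obtained before.

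Our proof borrows the following classical ideas:

- Miyata's splitting of the real part, and Darlington's parametrization with surplus factors;
- balanced lattices and partial removal of poles, for which see [14];
- the Takenaka–Malmquist basis [15] and Newman's rational approximation of a jump [16];
- a Bernstein inequality for rational functions, of the kind in [17];
- averaging over a family of Clark measures, due to Aleksandrov; see [18].

The forms of these tools that we need are derived below.

### 1.3 Contributions and Paper Overview

1. We prove that $\ell(Z)=O(n^9)$ for every positive-real $Z$ of degree $n$.
2. We give a realization with boundedly many elements per internal variable. Its cost is an explicit instantaneous term added to the admittance.
3. We prove that a sufficiently weak memory of degree $N$, in the presence of an instantaneous part, needs only $O(N^2)$ elements, however sharp its resonances are.
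4. We decompose an arbitrary positive-real function exactly into polynomially many pieces to which these realizations apply.

Section 2 introduces operations on networks and the internal variables. Section 3 states the theorems and deduces contribution 1 from contributions 2–4. Section 4 works through an example. The remaining proofs are in Appendix A.

### 1.4 Notation

We write $a\lesssim b$ if $a\le Cb$ for an absolute constant $C$. A real polynomial is *Hurwitz* if its coefficients are positive and its roots lie in $\operatorname{Re}s<0$. For such a polynomial $Q$, let $\theta(\omega)=\arg Q(i\omega)$, with $\theta(0)=0$. Then
$$\theta'(\omega)=\sum_{Q(p)=0}\frac{|\operatorname{Re}p|}{|i\omega-p|^2},\qquad \theta(\infty)=\frac\pi2\deg Q. \tag{1.2}$$
For $0\le\omega<\infty$ set $\Phi(s,\omega)=(1+\omega^2)s/(s^2+\omega^2)$, and set $\Phi(s,\infty)=s$. We use two standard facts [3, 4, 14].

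**(F1)** The reciprocal of a nonzero positive-real function is positive-real.

**(F2)** The poles of a positive-real function on $i\mathbb R\cup\{\infty\}$ are simple. Their principal parts add up to a sum $\sum_j\mu_j\Phi(s,\omega_j)$ with $\mu_j>0$, called the *lossless part*. Subtracting any of these terms leaves a positive-real function. A lossless part of degree $N$ is the impedance of a network with $N$ elements, and also the admittance of one.

Let $\mathcal P$ be the set of real rational functions of $\omega^2$ that are nonnegative and bounded for real $\omega$. Their degree is the degree in $\omega^2$. Let $\mathcal P_0$ consist of the nonzero members of $\mathcal P$ that vanish at $0$ and $\infty$. For $\rho\in\mathcal P$ define
$$\mathsf H\rho(s)=\frac2\pi\int_0^\infty\frac{s\,\rho(\omega)}{s^2+\omega^2}\,d\omega .$$
This is the unique real rational function with no poles in $\{\operatorname{Re}s\ge0\}\cup\{\infty\}$ whose real part at $i\omega$ is $\rho(\omega)$. It is positive-real and has the same degree as $\rho$. Every positive-real function is the sum of its lossless part and some $\mathsf H\rho$.

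## 2 Networks and Internal Variables

### 2.1 Operations on Networks

Connecting networks in series adds impedances, and connecting them in parallel adds admittances. The number $\ell$ is unchanged by $Z\mapsto cZ$, by $s\mapsto cs$ and by $s\mapsto1/s$. We need two further operations.

**Lemma 2.1 (Signed Networks).** *Let $y_1,\dots,y_M$ be admittances of elements and let $\epsilon_e=\pm1$. Then*
$$Y(s)=\min\Big\{\sum_{e=1}^My_e(s)(v_{i_e}-\epsilon_ev_{j_e})^2:\ v_0=0,\ v_1=1\Big\}$$
*is the admittance of a network with at most $2M$ elements.*

*Proof.* Take vertices $\pm i$, with $-0=0$. For each $e$, join $i_e$ to $\epsilon_ej_e$ and $-i_e$ to $-\epsilon_ej_e$ by elements of admittance $2y_e$. Hold the terminals $\pm1$ at potentials $\pm\frac12$. The energy in (1.1) is convex and invariant under $v_i\mapsto-v_{-i}$. It therefore has a minimizer with $v_{-i}=-v_i$, and its minimum is $Y(s)$. ∎

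**Lemma 2.2 (Limits).** *Suppose $\ell(Z_k)\le M$ and $Z_k(s)\to Z(s)\in(0,\infty)$ for every $s>0$. Then $\ell(Z)\le M$.*

*Proof.* Along a subsequence, the graph and the element types are fixed and every coefficient converges in $[0,\infty]$. Delete the edges whose coefficient tends to $0$, and contract those whose coefficient tends to $\infty$.

Fix $s>0$. The minimizers in (1.1) can be taken with values in $[0,1]$. Their energies are bounded, so any limit point is constant across contracted edges. Hence the new network has distinct terminals and admittance at most $1/Z(s)$. Using its minimizer as a trial potential in the original networks gives the opposite inequality. ∎

### 2.2 Internal Variables

**Definition 2.3 (Factorization).** A *factorization* of a nonzero $\rho\in\mathcal P$ is a pair of real polynomials $(P,Q)$ such that $Q$ is Hurwitz and nonconstant, $P$ is even or odd, and $T=P/Q$ satisfies $|T(i\omega)|^2=\rho(\omega)$. Common factors are allowed.

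To construct one, write $\rho=|P_1P_2/Q_1|^2$ on the imaginary axis, where $P_2$ and $Q_1$ are Hurwitz and the roots of $P_1$ are imaginary. The *standard* choice is
$$P=P_1(s)P_2(s)P_2(-s),\qquad Q=Q_1P_2 .$$
Here $\deg Q\le2\deg\rho$, and the roots of $Q$ are the zeros and poles of $\rho(-is)$ in $\operatorname{Re}s<0$. *Padding at* $k>0$ means multiplying $P$ by $k^2-s^2$ and $Q$ by $(s+k)^2$. The padded pair is a factorization of the same $\rho$.

Given a factorization, write $Q=Q_a+Q_b$, where $Q_a$ has the parity of $P$ and $Q_b$ the opposite parity. Set $y=Q_a/Q_b$.

**Lemma 2.4 (Internal Variables).** *There are at most $\deg Q+1$ frequencies $\omega_j\in[0,\infty]$, called modes, and weights $\mu_j>0$, such that $y=\sum_j\mu_j\Phi(s,\omega_j)$. The numbers $\tau_j=T(i\omega_j)$ are real, and for $s>0$*
$$\mathsf H\rho(s)=\min_{v\in\mathbb R}\Big\{v^2+\sum_j\mu_j\Phi(s,\omega_j)(v-\tau_j)^2\Big\}. \tag{2.1}$$
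*Moreover:*

1. *If $k>0$ and $Q(-k)=0$, then $y(k)=1$.*
2. *The modes in $(0,\infty)$ are the solutions of $\theta(\omega)\in\theta_*+\pi\mathbb Z$, where $\theta_*=0$ for even $P$ and $\theta_*=\pi/2$ for odd $P$. They satisfy $\mu_j(1+\omega_j^2)=2/\theta'(\omega_j)$.*

*Proof.* Let $B(s)=Q(-s)/Q(s)$. Then $|B|<1$ in $\operatorname{Re}s>0$ and $y=(1\pm B)/(1\mp B)$. So $y$ is positive-real. It is also odd, and therefore equals its lossless part. Statement 1 follows from $B(k)=0$. Statement 2 follows because $y(i\omega)$ is $-i\cot\theta$ for even $P$ and $i\tan\theta$ for odd $P$.

The function $y_1=P/Q_b=T(1+y)$ is odd and its poles are among those of $y$. At each of these, the even function $y_1/y$ takes the real value $\tau_j$. Thus $y_1=\sum_j\mu_j\tau_j\Phi(s,\omega_j)$. Put $y_2=\sum_j\mu_j\tau_j^2\Phi(s,\omega_j)$. The minimum in (2.1) equals
$$y_2-\frac{y_1^2}{1+y}=\frac{y_2+(y_2y-y_1^2)}{1+y}.$$
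The double poles cancel in $y_2y-y_1^2$, so this function has no poles in $\{\operatorname{Re}s\ge0\}\cup\{\infty\}$. Its real part on the imaginary axis is $|y_1|^2/|1+y|^2=\rho$. It is therefore $\mathsf H\rho$. ∎

Formula (2.1) describes undamped oscillators attached to one dashpot. The $j$th oscillator is driven through a lever of ratio $\tau_j$. These levers are what must be eliminated.

## 3 Main Theorems: Statement and Interpretation

**Theorem 3.1 (Polynomial Synthesis).** *There is an absolute constant $C$ such that every nonzero positive-real function $Z$ of degree at most $n$, where $n\ge1$, satisfies*
$$\ell(Z)\le Cn^9 .$$

In particular, a passive model with $r$ internal variables is reproduced exactly by $O((r+1)^9)$ springs, dashpots and inerters.

Subsection 3.1 trades the levers for an instantaneous term. Subsections 3.2 and 3.3 identify two classes of functions that can supply this term. Subsection 3.4 reduces the general case to those classes.

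### 3.1 Realization of the Internal Variables

**Theorem 3.2 (Realization without Levers).** *Let $(P,Q)$ be a factorization of $\rho$. Let $k>0$, and let $\lambda>0$ satisfy $\lambda\ge\max_j|\tau_j|$. Put $c_j=|\tau_j|(\lambda-|\tau_j|)$ and suppose that*
$$\kappa_0\ge\sum_{\omega_j\le k}\mu_j(1+\omega_j^2)c_j,\qquad \kappa_\infty\ge\sum_{\omega_j>k}\mu_j(1+\omega_j^{-2})c_j .$$
*Then $\mathsf H\rho+\kappa_\infty s+\kappa_0/s$ is the admittance of a network with $\lesssim\deg Q$ elements.*

The proof is in Appendix A.1. A mode with $|\tau_j|=\lambda$ contributes nothing to the two sums, a fact used in Subsection 3.3.

### 3.2 Weak Memory

The parameter $\lambda$ must dominate the tallest resonance. The next theorem removes this dependence: only the value of the memory at one real point matters.

**Theorem 3.3 (Weak Memory).** *There is an absolute constant $c_0>0$ with the following property. Let $A,k>0$ and $N\ge1$. Let $G$ be positive-real of degree at most $N$, with $G(k)\le c_0A/N^3$. Then $A(s/k+k/s)+G(s)$ is the admittance of a network with $\lesssim N^2$ elements.*

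The proof is in Appendix A.2. Weak memory arises by inversion. Up to a constant factor, $1/\mathsf H\rho$ is a harmonic mean of the admittances $s/\omega+\omega/s$. As in [1], a harmonic mean has an instantaneous part and a memory. The memory is small when the quantities being averaged are nearly equal.

Put $\psi(t)=\cosh t-\operatorname{sech}t$. Call $\rho\in\mathcal P_0$ *$\varepsilon$-narrow* if, for some $t_0\in\mathbb R$,
$$\int_{\mathbb R}\psi(t-t_0)\rho(e^t)\,dt\le\varepsilon\int_{\mathbb R}\rho(e^t)\,dt .$$

**Corollary 3.4 (Narrow Pieces).** *Suppose $\rho$ has degree at most $N$ and is $\varepsilon$-narrow, with $\varepsilon\le\min\{\frac12,\frac{c_0}{12N^3}\}$. Then $\ell(\mathsf H\rho)\lesssim N^2$.*

*Proof.* Rescale so that $t_0=0$ and $d\nu=\frac2\pi\rho(e^t)dt$ is a probability measure. Set $M_\pm=\int e^{\pm t}d\nu$. Then $\mathsf H\rho(s)\sim M_+/s$ at infinity and $\mathsf H\rho(s)\sim M_-s$ at zero. By (F1) and (F2),
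$$\frac1{\mathsf H\rho}=\frac{s}{M_+}+\frac1{M_-s}+G,$$
where $G$ is positive-real of degree at most $N$.

Let $c=\int\cosh t\,d\nu$ and $d=\int\operatorname{sech}t\,d\nu$. Then $d\le1\le c\le d+\varepsilon$, $\mathsf H\rho(1)=d/2$ and $M_++M_-=2c\le3$. Hence $G(1)\le2/d-2/c\le4\varepsilon$ and $1/M_\pm\ge\frac13$. Apply Theorem 3.3 with $A=\frac13$, and add at most two elements in parallel. ∎

### 3.3 Flat Bands

Narrow pieces alone are not enough, because $\rho$ may be nearly constant over an arbitrarily large range of frequencies. Such ranges need a separate construction.

For the rest of this section, $n$ exceeds a large absolute constant and $\rho\in\mathcal P_0$ has degree at most $n$. Let $\alpha_1<\dots<\alpha_q$ be the moduli of the finite nonzero complex zeros and poles of $\rho$. Thus $q\le2n$. Put $\alpha_0=0$ and $\alpha_{q+1}=\infty$.

A *band* is an interval $(\alpha,\beta)=(n\alpha_i,\alpha_{i+1}/n)$ with $\beta\ge n^{10}\alpha$. For a band, write
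$$\chi(\omega)=\alpha^2/|\omega|^2+|\omega|^2/\beta^2 .$$
The function $\rho$ is a monomial $h\omega^{2j}$, with $h>0$ and $|j|\le n$, times at most $2n$ factors. Each factor is either $(1-\omega^2/z)^{\pm1}$ with $|z|\ge\alpha_{i+1}^2$, or $(1-z/\omega^2)^{\pm1}$ with $|z|\le\alpha_i^2$. Each differs from $1$ by $O(n^{-2}\chi)$ in the annulus $\alpha\le|\omega|\le\beta$. Consequently
$$\Big|\frac{\rho(\omega)}{h\omega^{2j}}-1\Big|\le\frac{\chi(\omega)}{100}\qquad\text{for complex }\omega\text{ with }\alpha\le|\omega|\le\beta. \tag{3.1}$$

The band is *flat* if $j=0$. Since $\rho\in\mathcal P_0$, the first band has $j\ge1$ and the last has $j\le-1$. For a flat band define
$$a=n^2\alpha,\qquad b=\beta/n^2,\qquad D(\omega)=\frac{b^2}{\omega^2+b^2}-\frac{a^2}{\omega^2+a^2}=\int_a^b\frac{2x\omega^2\,dx}{(\omega^2+x^2)^2}. \tag{3.2}$$

**Theorem 3.5 (Removal of a Flat Band).** *For each flat band there is $W\in\mathcal P$ of degree $\lesssim n$ such that*
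$$0\le W\le D\ \text{ on }\mathbb R,\qquad 1-W\lesssim n^8\chi\ \text{ on }[\alpha,\beta],\qquad \ell(\mathsf H(\rho W))\lesssim n .$$

The proof is in Appendix A.3. The intervals $[a,b]$ of different flat bands are disjoint, and the integrand in (3.2) has integral $1$ over $(0,\infty)$. Summing over the flat bands, we therefore obtain
$$\rho_0:=\rho\Big(1-\sum W\Big)\in\mathcal P_0,\qquad \deg\rho_0\lesssim n^2. \tag{3.3}$$

### 3.4 Decomposition into Narrow Pieces

**Theorem 3.6 (Narrow Decomposition).** *The function $\rho_0$ is a sum of at most $2n^5$ functions in $\mathcal P_0$. Each has degree $\lesssim n^2$ and is $\varepsilon$-narrow with $\varepsilon\lesssim n^{-7}$.*

The proof is in Appendix A.4. The essential feature is that the pieces become narrow faster than their degree grows.

*Proof of Theorem 3.1.* We may assume that $n$ is large. By (F2) the lossless part costs at most $n$ elements, so it suffices to treat $Z=\mathsf H\rho$.

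Multiply $\rho$ by $\omega^2/((\omega^2+\gamma^2)(1+\gamma^2\omega^2))$. This puts it in $\mathcal P_0$ and raises its degree by at most two. The corresponding impedances converge to $Z$ on $s>0$ as $\gamma\to0$. By Lemma 2.2 we may therefore assume $\rho\in\mathcal P_0$.

There are at most $2n$ flat bands, and each costs $O(n)$ elements by Theorem 3.5. The pieces in Theorem 3.6 have degree at most $N$, with $N\lesssim n^2$, and are $O(n^{-7})$-narrow. For large $n$, Corollary 3.4 realizes each with $O(n^4)$ elements. Since $\mathsf H$ is linear, connecting all these networks in series gives $Z$. The total is $O(n^2)+O(n^5\cdot n^4)$. ∎

## 4 A Worked Example

This example shows the mechanism of Theorem 3.2. Take $P=s^2+3$ and $Q=s^2+s+1$. Then
$$\rho(\omega)=\frac{(3-\omega^2)^2}{(1-\omega^2)^2+\omega^2},\qquad \mathsf H\rho=\frac{s^2+4s+9}{s^2+s+1}.$$
The real part vanishes at $\omega=\sqrt3$, which is the situation that calls for a Bott–Duffin cycle.

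Here $y=1/s+s$. The modes are $0$ and $\infty$, with unit weights and with ratios $3$ and $1$. Choosing $\lambda=3$ gives $\kappa_0=0$ and $\kappa_\infty=2$. The construction produces the energy
$$(9/s+3s)(v-1)^2+(6s+9)v^2 ,$$
which belongs to a network of four elements. Its minimum is
$$\frac{(9/s+3s)(6s+9)}{9/s+9s+9}=2s+\frac{s^2+4s+9}{s^2+s+1}.$$
Thus a parallel capacitance of $2$ has taken the place of the levers.

## 5 Conclusions

Every rational positive-real function has a transformerless realization of polynomial size. The exponential growth in the Bott–Duffin procedure is therefore not forced by the problem.

Three questions remain. First, we have not optimized the exponent $9$, and counting parameters gives only a linear lower bound. Second, our constants are large, so the theorem gives no improvement at small degree; a practical version would be useful. Third, Lemma 2.1 generally produces networks that are not series-parallel. We do not know whether series-parallel networks of polynomial size suffice.

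## References

[1] K. Bhattacharya, B. Liu, A. M. Stuart, M. Trautner. Learning Markovian homogenized models in viscoelasticity. *Multiscale Model. Simul.* 21 (2023), 641–679. arXiv:2205.14139.

[2] M. C. Smith. Synthesis of mechanical networks: the inerter. *IEEE Trans. Automat. Control* 47 (2002), 1648–1662.

[3] R. M. Foster. A reactance theorem. *Bell System Tech. J.* 3 (1924), 259–267.

[4] O. Brune. Synthesis of a finite two-terminal network whose driving-point impedance is a prescribed function of frequency. *J. Math. Phys.* 10 (1931), 191–236.

[5] S. Darlington. Synthesis of reactance 4-poles which produce prescribed insertion loss characteristics. *J. Math. Phys.* 18 (1939), 257–353.

[6] R. Bott, R. J. Duffin. Impedance synthesis without use of transformers. *J. Appl. Phys.* 20 (1949), 816.

[7] F. M. Reza. Synthesis without ideal transformers. *J. Appl. Phys.* 25 (1954), 807–808.

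[8] R. H. Pantell. A new method of driving-point impedance synthesis. *Proc. IRE* 42 (1954), 861.

[9] A. Fialkow, I. Gerst. Impedance synthesis without mutual coupling. *Quart. Appl. Math.* 12 (1955), 420–422.

[10] F. Miyata. A new system of two-terminal network synthesis. *IRE Trans. Circuit Theory* 2 (1955), 297–302.

[11] R. E. Kalman. Old and new directions of research in system theory. In *Perspectives in Mathematical System Theory, Control, and Signal Processing*, Springer, 2010, 3–13.

[12] T. H. Hughes, M. C. Smith. On the minimality and uniqueness of the Bott–Duffin realization procedure. *IEEE Trans. Automat. Control* 59 (2014), 1858–1873.

[13] T. H. Hughes. Why RLC realizations of certain impedances need many more energy storage elements than expected. *IEEE Trans. Automat. Control* 62 (2017), 4333–4346.

[14] E. A. Guillemin. *Synthesis of Passive Networks*. Wiley, 1957.

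[15] J. L. Walsh. *Interpolation and Approximation by Rational Functions in the Complex Domain*. American Mathematical Society, 1935.

[16] D. J. Newman. Rational approximation to $|x|$. *Michigan Math. J.* 11 (1964), 11–14.

[17] P. Borwein, T. Erdélyi. Sharp extensions of Bernstein's inequality to rational spaces. *Mathematika* 43 (1996), 413–423.

[18] J. A. Cima, A. L. Matheson, W. T. Ross. *The Cauchy Transform*. American Mathematical Society, 2006.

## Appendix A Proofs

### A.1 Proof of Theorem 3.2

Fix a mode and write $\tau_j=\lambda\epsilon t$, with $\epsilon=\pm1$ and $0\le t\le1$. Note that $\lambda^2t(1-t)=c_j$. For $y',y''>0$, completing the square gives
$$\min_x\Big\{y'\big[t(x-\epsilon)^2+(1-t)x^2\big]+y''(x-v)^2\Big\}=\frac{y'y''}{y'+y''}(v-\epsilon t)^2+y't(1-t). \tag{A.1}$$

Suppose $0<\omega_j<\infty$. Let $y'$ and $y''$ be the two admittances
$$\lambda^2\mu_j(1+\omega_j^2)/s\qquad\text{and}\qquad\lambda^2\mu_j(1+\omega_j^{-2})s .$$
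Take $y'$ to be the first if $\omega_j\le k$, and the second otherwise. In both cases $y'y''/(y'+y'')=\lambda^2\mu_j\Phi(s,\omega_j)$. If $\omega_j\in\{0,\infty\}$, set $x=v$, omit $y''$, and take $y'=\lambda^2\mu_j\Phi(s,\omega_j)$.

In every case the mode contributes the energy
$$\mu_j\Phi(s,\omega_j)(\lambda v-\tau_j)^2+\begin{cases}\mu_j(1+\omega_j^2)c_j/s,&\omega_j\le k,\\ \mu_j(1+\omega_j^{-2})c_j\,s,&\omega_j>k.\end{cases}$$

Use a separate variable $x$ for each mode. Sum over the modes, add $\lambda^2v^2$, and minimize over $v$. By (2.1) the result is $\mathsf H\rho$ plus the displayed multiples of $1/s$ and $s$. The energy has the form in Lemma 2.1, with at most $3(\deg Q+1)+1$ terms. At most two more elements in parallel raise the coefficients to $\kappa_0$ and $\kappa_\infty$. ∎

### A.2 Proof of Theorem 3.3

We need two lemmas.

**Lemma A.1 (Bernstein Inequality).** *Let $G$ be a real rational function, bounded at infinity, whose denominator divides a Hurwitz polynomial $Q$. If $|\operatorname{Re}G|\le M$ on the imaginary axis, then for $\omega\ge0$*
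$$|\operatorname{Im}G(i\omega)|\le4M\omega\,\theta'(\omega),\qquad |\operatorname{Im}G(i\omega)|\le2\pi M\deg Q .$$

*Proof.* Let $f(s)=(G(s)+G(-s))/2$, which equals $\operatorname{Re}G$ on the imaginary axis. Let $B(s)=Q(-s)/Q(s)$. For $s,s'$ in the right half-plane, the Poisson formula gives
$$G(s)-G(s')=\frac{s'-s}{\pi}\int_{\mathbb R}\frac{f(ix)\,dx}{(s-ix)(s'-ix)} .$$
The functions $f/B$ and $f/B^2$ are bounded and analytic in the left half-plane. By Cauchy's theorem, the integral is therefore unchanged if the integrand is multiplied by $(1-B(s)/B(ix))(1-B(s')/B(ix))$.

The Poisson formula also gives
$$\frac1\pi\int_{\mathbb R}\frac{|1-B(s)/B(ix)|^2}{|s-ix|^2}\,dx=\frac{1-|B(s)|^2}{\operatorname{Re}s},$$
and this tends to $4\theta'(\omega)$ as $s\to i\omega$. The Cauchy–Schwarz inequality now yields
$$|G(i\omega)-G(i\omega')|\le4M|\omega-\omega'|\sqrt{\theta'(\omega)\theta'(\omega')} .$$
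Taking $\omega'=-\omega$ proves the first bound. Letting $\omega'\to\omega$ gives $|G'(i\omega)|\le4M\theta'(\omega)$. Integrating from $0$, where $G$ is real, proves the second. ∎

For $\operatorname{Re}p=-\gamma<0$ define
$$M_p(\omega)=\gamma(1+\omega^2)\big(|i\omega-p|^{-2}+|i\omega-\bar p|^{-2}\big)\in\mathcal P .$$

**Lemma A.2 (One Resonance).** *Suppose $\rho\in\mathcal P$ has degree at most $N$, where $N\ge1$, and $\rho\le mM_p$. Then for some $\kappa\lesssim N^2m$, the function $\mathsf H\rho+\kappa(s+1/s)$ is the admittance of a network with $\lesssim N$ elements.*

*Proof.* The substitution $s\mapsto1/s$ replaces $M_p$ by $M_{1/p}$. We may therefore assume that $a:=|p|\le1$, and also that $\operatorname{Im}p\ge0$. For $\omega\ge0$,
$$\rho(\omega)\le\frac{2m\gamma(1+\omega^2)}{|i\omega-p|^2}\le\frac{10m}{\gamma}=:\lambda^2. \tag{A.2}$$

Pad the standard factorization at $1$, at $a$, and at a point $k\in[a,2a]$ to be chosen. Then $\deg Q\lesssim N$ and $y(1)=y(a)=1$. By Theorem 3.2 with threshold $1$, it suffices to prove
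$$\sum_j\mu_j\lambda|\tau_j|\lesssim N^2m. \tag{A.3}$$
From (A.2),
$$\lambda|\tau_j|\lesssim m\,\frac{(1+\omega_j^2)^{1/2}}{|i\omega_j-p|}. \tag{A.4}$$
We divide the modes into four groups. The choice of $k$ matters only for the last.

*Modes with $\omega_j>10a$ and $\omega_j\ge1/10$.* Here (A.4) is $\lesssim m$, and $\sum_j\mu_j=y(1)=1$. These modes contribute $\lesssim m$.

*Modes with $\omega_j\le10a$ and $\omega_j\notin[a/2,2a]$.* Here (A.4) is $\lesssim m/a$. Also $\Phi(a,\omega_j)\ge1/(101a)$, so the weights of these modes sum to at most $101a\,y(a)=101a$. They contribute $\lesssim m$.

*Modes with $10a<\omega_j<1/10$.* Set
$$G=T\varphi,\qquad\varphi(s)=\frac{(s-p)(s-\bar p)}{(s+a)(s+1)} .$$
Because of the padding at $a$ and $1$, the denominator of $G$ divides $Q$. By (A.2), $|G|^2\le4m\gamma$ on the imaginary axis.

At such a mode, $\varphi(i\omega_j)/(i\omega_j)$ is a product of four factors of the form $(1+z)^{\pm1}$ with $|z|\le1/10$. Since $\tau_j$ is real, it follows that $|\operatorname{Im}G(i\omega_j)|\ge\omega_j|\tau_j|/3$. Lemma A.1 then gives $|\tau_j|\lesssim\sqrt{m\gamma}\,\theta'(\omega_j)$. By Lemma 2.4, $\mu_j\le2/\theta'(\omega_j)$. Each of these modes thus contributes $\lesssim m$, and together they contribute $\lesssim Nm$.

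*Modes with $\omega_j\in[a/2,2a]$.* By (A.4) and Lemma 2.4, these contribute $\lesssim mS(k)^2$, where
$$S(k)=\sum_{\omega_j\in[a/2,2a]}\big(\theta'(\omega_j)\,|\omega_j-\operatorname{Im}p|\big)^{-1/2}.$$
This quantity is invariant under rescaling of frequency, so take $a=1$ in estimating it.

Write $\theta=\theta_0+2\arctan(\omega/k)$, where $\theta_0$ is independent of $k$. Padding does not change $\theta_*$. Each mode in $(0,\infty)$ is therefore a smooth function of $k$, and in the present range
$$\frac{d\omega_j}{dk}=\frac{2\omega_j}{(k^2+\omega_j^2)\,\theta'(\omega_j)}\gtrsim\frac1{\theta'(\omega_j)} .$$
At fixed $\omega$, the phase $\theta$ varies strictly monotonically, and by less than $\pi$, as $k$ runs over $[1,2]$. Thus a given $\omega$ is a mode for at most one such $k$. Changing variables gives
$$\int_1^2S(k)\,dk\lesssim\int_{1/2}^2\frac{(\theta_0'(\omega)+2)^{1/2}}{|\omega-\operatorname{Im}p|^{1/2}}\,d\omega .$$

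Insert (1.2) and use subadditivity of the square root. After an affine change of variable, each root contributes at most
$$\sup_{x_0}\int_{\mathbb R}(1+x^2)^{-1/2}|x-x_0|^{-1/2}dx<\infty .$$
Hence $S(k)\lesssim N$ for some $k$. This proves (A.3). ∎

*Proof of Theorem 3.3.* Rescale so that $k=1$. Realize the lossless part of $G$ separately, in parallel. This only decreases $G(1)$, so we may assume $G=\mathsf H\rho$ with $\rho\ne0$.

Write $\rho=|P_0/Q_0|^2$ on the imaginary axis, with $Q_0$ Hurwitz and $\deg P_0\le\deg Q_0\le N$. List the roots of $(s+1)Q_0$ as $p_l$, with multiplicity, and put $\gamma_l=-\operatorname{Re}p_l$. The Takenaka–Malmquist functions
$$\phi_l(s)=\frac{\sqrt{2\gamma_l}}{s-p_l}\prod_{i<l}\frac{s+\bar p_i}{s-p_i}$$
are orthonormal in $L^2(i\mathbb R,d\omega/2\pi)$. They span the strictly proper rational functions with denominator $(s+1)Q_0$. Hence
$$\frac{P_0}{(s+1)Q_0}=\sum_l z_l\phi_l,\qquad\sum_l|z_l|^2=\frac{G(1)}2 .$$

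Apply the Cauchy–Schwarz inequality, and average the result over $\pm\omega$. With $m_l=(N+1)|z_l|^2$ this gives
$$\rho\le M:=\sum_lm_lM_{p_l},\qquad\sum_lm_l\lesssim N\,G(1).$$
Set $\rho_l=\rho\,m_lM_{p_l}/M$. These functions sum to $\rho$, have degree $\lesssim N$, and satisfy $\rho_l\le m_lM_{p_l}$.

Connect in parallel the networks given by Lemma A.2. The result has $\lesssim N^2$ elements and admittance $G+\kappa(s+1/s)$, with $\kappa\lesssim N^3G(1)$. If $c_0$ is small enough then $\kappa\le A$, and at most two further elements complete the network. ∎

### A.3 Proof of Theorem 3.5

We construct a realizable impedance first and read off $W$ afterwards. Put $R=n^2$, so that $a=R\alpha$, $b=\beta/R$ and $R^2a/b\le1/2$. Define
$$u=\frac{\rho/h}{1+(\rho/h-1)^2},\qquad\tilde\rho=uD,\qquad G=\mathsf H\tilde\rho,\qquad F(s)=R\Big(\frac sb+\frac as\Big).$$
Then $0\le u\le5/4$ on $\mathbb R$ and $\deg\tilde\rho\lesssim n$. By (3.1), $u$ has no zeros or poles in the annulus $\alpha\le|\omega|\le\beta$, and $|u-1|\le\chi/50$ on $[\alpha,\beta]$.

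**Step 1: Realization of $F+G$.** In the standard factorization of $\tilde\rho$, the polynomial $Q$ has simple roots at $-a$ and $-b$. All its other roots lie outside the annulus.

Consider the increase of $\theta$ over $[a/10,10b]$. The roots $-a$ and $-b$ contribute less than $\pi-2\arctan(1/10)$. By (1.2), the others contribute $\lesssim n(1/\beta+\alpha/\omega^2)$ to $\theta'$, and hence $\lesssim n/R$ in total. For large $n$ the increase is less than $\pi$. The interval therefore contains at most one mode.

Outside $[a/10,10b]$ we have $\tilde\rho\le1/80$, whereas $\tilde\rho\ge1/3$ on $[a,b]$. If a mode lies in $[a,b]$, its ratio is thus the largest in modulus. In that case let $\lambda$ be this modulus, so that $c_j=0$ for that mode. Otherwise let $\lambda^2=5/4$. In both cases $c_j\le\lambda^2/4\le1/2$ for all $j$, and only modes outside $[a,b]$ have $c_j\neq0$.

Since $y(a)=y(b)=1$,
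$$\sum_{\omega_j<a}\mu_j(1+\omega_j^2)\le2a\,y(a)=2a,\qquad\sum_{\omega_j>b}\mu_j(1+\omega_j^{-2})\le\frac{2y(b)}b=\frac2b .$$
Theorem 3.2, with threshold $b$, shows that $F+G$ is the admittance of a network with $\lesssim n$ elements.

**Step 2: Size of $F+G$.** Let $\zeta^2=\omega^2/b^2+a^2/\omega^2=R^2\chi$. We have $1-D\le\zeta^2$. We also have $|u-1|\le\zeta^2$ for all $\omega>0$, since $\zeta\ge R$ outside $[\alpha,\beta]$. Hence $|\tilde\rho-1|\le2\zeta^2$, and
$$1-4\zeta^2\le\tilde\rho^2\le1+5\zeta^2 .$$

No root of $Q$ has modulus strictly between $a$ and $b$. Thus $\theta'(\omega)\lesssim n(1/b+a/\omega^2)$ for $2a\le\omega\le b/2$, and the first bound of Lemma A.1 gives $|\operatorname{Im}G(i\omega)|\lesssim n\zeta$ there. Elsewhere $\zeta\ge1/2$, and the second bound gives the same estimate. For large $n$, therefore, $|\operatorname{Im}G|\le R\zeta/10$.

Next, $(\operatorname{Im}F)^2=R^2\zeta^2-2R^2a/b$. Use $x^2/2-x'^2\le(x+x')^2\le2x^2+2x'^2$, and put $\sigma=1-R^2a/b\ge1/2$. On the imaginary axis this gives
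$$\sigma\le|F+G|^2\le1+3R^2\zeta^2. \tag{A.5}$$

**Step 3: The weight $W$.** The impedance $h\sigma/(F+G)$ has a network with $\lesssim n$ elements. By (A.5) it has no poles on $i\mathbb R\cup\{\infty\}$. Its real part on the axis is $\rho W$, where
$$W=\frac{\sigma D}{\big(1+(\rho/h-1)^2\big)\,|F+G|^2}.$$
So this impedance is $\mathsf H(\rho W)$. The degree of $W$ is $\lesssim n$, and $0\le W\le D$ by (A.5). Finally $1-\sigma\le R^2\zeta^2$, so on $[\alpha,\beta]$
$$1-W\le(1-\sigma)+(1-D)+(\rho/h-1)^2+3R^2\zeta^2\lesssim R^2\zeta^2=n^8\chi .\qquad∎$$

### A.4 Proof of Theorem 3.6

We work in the variable $t=\log\omega$, with the measure $d\nu=\rho_0(e^t)\,dt$. Set $\delta=n^{-7/2}$ and $\eta=n^{-24}$.

**Step 1: Cells and weights.** Divide $\mathbb R$ into grid intervals of length $\delta$. For each band, merge the grid intervals contained in
$$[\log\alpha+25\log n,\ \log\beta-25\log n],$$
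if there are any, into one *long cell*. Every remaining grid interval is a *short cell*. The total number of cells is $\lesssim n\log n/\delta$, and hence at most $n^5$. Denote the cells by $I_l$. Let $d_l(t)=\operatorname{dist}(t,I_l)$ and $\tilde I_l=\{d_l<\delta\}$.

We construct $w_l\in\mathcal P$, of degree $\lesssim\log^3n$, such that
$$\sum_lw_l=1,\qquad w_l(e^t)\le\eta\,e^{-2d_l(t)}\quad\text{for }t\notin\tilde I_l. \tag{A.6}$$
For $c\in\mathbb R$, the function $x=\tanh(t-c)$ is rational in $\omega^2$. Put
$$g(x)=\prod_{i=0}^{\lceil\log_2(2/\delta)\rceil}\Big(\frac{2^{-i}-x}{2^{-i}+x}\Big)^{\lceil12\log n\rceil}.$$
Suppose $t-c\ge\delta$. Every fraction then has modulus at most $1$. The fraction with $i=0$ equals $e^{-2(t-c)}$, and at least one with $i\ge1$ has modulus at most $1/3$. Hence $g^2\le\eta e^{-2(t-c)}$. Also $g(-x)=1/g(x)$.

The functions $g^2/(1+g^2)$ and $1/(1+g^2)$ therefore form a partition of unity of degree $\lesssim\log^2n$. The first is small to the right of $c$ and the second is small to the left.

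Bisect the ordered list of cells repeatedly. At each bisection, multiply the two halves by this pair of functions, with $c$ their common boundary. Each $w_l$ is then a product of $\lesssim\log n$ factors with values in $[0,1]$, including one for each finite endpoint of $I_l$. This proves (A.6).

Write $\nu_l=w_l\nu$, and call $\nu_l$ the *piece* of the cell $I_l$.

**Step 2: An envelope.** For a short cell with center $t_l$, put $m_l=\nu_l(\mathbb R)$ and $U_l(t)=m_le^{-|t-t_l|}$. Let $U=\max_lU_l$. The function $\log U$ is $1$-Lipschitz.

Suppose $I_l$ and both its neighbors are short. By (A.6),
$$\nu(I_l)\le m_{l-1}+m_l+m_{l+1}+n^5\eta\,\nu(I_l),$$
and therefore
$$\nu(I_l)\lesssim\min_{I_l}U. \tag{A.7}$$

Now consider a band that contains a long cell, with $h$ and $j$ as in (3.1). Let $\omega\in[\alpha,2\alpha]\cup[\beta/2,\beta]$, ignoring an endpoint equal to $0$ or $\infty$. No interval $[a,b]$ of a flat band meets $(\omega/4,4\omega)$. By (3.2), $\sum W\le2/17$ at $\omega$, so $\rho_0\ge\rho/2$ there.

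Apply (A.7) to the first and last grid intervals in $[\log\alpha,\log\beta]$. Since $|j|\delta\le n\delta$ is small,
$$U(\log\alpha)\gtrsim\delta h\alpha^{2j}\ \ \text{if }\alpha>0,\qquad U(\log\beta)\gtrsim\delta h\beta^{2j}\ \ \text{if }\beta<\infty .$$
There are three cases on $[\alpha,\beta]$:

- If $j\ge1$, then $\rho_0\lesssim h\beta^{2j}(\omega/\beta)^2$ and $U\gtrsim\delta h\beta^{2j}(\omega/\beta)$.
- If $j\le-1$, then $\rho_0\lesssim h\alpha^{2j}(\alpha/\omega)^2$ and $U\gtrsim\delta h\alpha^{2j}(\alpha/\omega)$.
- If $j=0$, then $\rho_0\lesssim hn^8\chi$ by Theorem 3.5, and $U\gtrsim\delta h(\alpha/\omega+\omega/\beta)$.

In each case $\rho_0/U\lesssim\delta^{-1}n^8(\alpha/\omega+\omega/\beta)$. For every long cell, integration gives
$$\int_{\tilde I_l}\frac{d\nu}U\lesssim\delta^{-1}n^8n^{-25}\le n^{-13}. \tag{A.8}$$
A short cell adjacent to a long cell is covered, up to an endpoint, by the corresponding $\tilde I_l$. So (A.7) and (A.8) imply
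$$\int_{\mathbb R}\frac{d\nu}U\lesssim n^5. \tag{A.9}$$

**Step 3: Heavy pieces.** Call a piece *heavy* if its cell is short and $m_l\ge n^{-12}U(t_l)$. Call all other pieces *light*.

For a heavy piece, $\psi(t-t_l)\lesssim\delta^2$ on $\tilde I_l$. Outside $\tilde I_l$, (A.6) gives
$$\psi(t-t_l)\,w_l\lesssim\eta e^{-|t-t_l|}\le\eta\,U(t_l)/U(t).$$
Together with (A.9), this yields
$$\int\psi(t-t_l)\,d\nu_l\lesssim\delta^2m_l+\eta n^5U(t_l)\lesssim n^{-7}m_l. \tag{A.10}$$
Thus heavy pieces are narrow.

If $U_i(t)=U(t)$ at some point $t$, the Lipschitz property of $\log U$ forces $m_i=U(t_i)$. Every such $\nu_i$ is therefore heavy.

**Step 4: Light pieces.** Let $\nu_l$ be light. Choose $i$ and $i'$ such that $U_i$ and $U_{i'}$ attain $U$ at the finite endpoints of $I_l$, with $i=i'$ if there is only one.

Then $\max(U_i,U_{i'})\ge U/2$ on $I_l$. For a short cell this holds because $e^{2\delta}\le2$. On a long cell it holds because every $U_{l'}$ is a multiple of $e^t$ or of $e^{-t}$ there. It follows that $\max(U_i,U_{i'})\ge\frac12e^{-2d_l}U$ on all of $\mathbb R$. By (A.6) and (A.9),
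$$\int\frac{d\nu_l}{\max(U_i,U_{i'})}\lesssim\int_{\tilde I_l}\frac{d\nu_l}U+\eta n^5\lesssim n^{-12}. \tag{A.11}$$
The last step uses (A.8) for a long cell, and $m_l<n^{-12}U(t_l)$ for a short one.

Put $V_i=m_i/\cosh(t-t_i)\ge U_i$. Its square is a rational function of $\omega^2$ of degree two. Split $\nu_l$ into two parts with the weights
$$\frac{V_i^2}{V_i^2+V_{i'}^2}\qquad\text{and}\qquad\frac{V_{i'}^2}{V_i^2+V_{i'}^2}.$$
By (A.11), the first part $\nu'$ satisfies
$$\int\psi(t-t_i)\,d\nu'\le m_i\int\frac{V_i}{V_i^2+V_{i'}^2}\,d\nu_l\lesssim n^{-12}m_i .$$

Add to $\nu'$ the fraction $\nu_i/(4n^5)$ of the heavy piece $\nu_i$. The sum has mass at least $m_i/(4n^5)$. By (A.10), its integral against $\psi(t-t_i)$ is $\lesssim n^{-12}m_i$. It is therefore $O(n^{-7})$-narrow. Treat the second part in the same way, using $i'$.

There are at most $2n^5$ such parts, so each heavy piece gives away at most half of itself. What remains of it is a positive multiple of the original piece, and is still narrow.

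We have written $\nu$ as a sum of at most $2n^5$ measures, each $O(n^{-7})$-narrow. Each density is $\rho_0$ times a member of $\mathcal P$ of degree $\lesssim\log^3n$. By (3.3), each belongs to $\mathcal P_0$ and has degree $\lesssim n^2$. ∎
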